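\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{example}{Example}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\Ent}{\mathrm H}
\newcommand{\Inf}{\mathrm I}
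\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}

\title[Self-similar directions on translation surfaces]{Equidistribution and stiffness for self-similar directions on translation surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on every translation surface, almost every direction in the middle-thirds Cantor set defines a Teichm\"uller geodesic which equidistributes in the $\SL_2(\R)$-orbit closure. To do so, we show that the ergodic stationary measures of an associated finitely supported random walk are affine.

The result holds in all strata, and for all self-similar measures satisfying an arithmetic condition on the contraction ratios. Rational ratios satisfy it, and so does any common ratio which is not an algebraic unit. This extends the theorem of Chaika and Eskin, which concerns Lebesgue measure.

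The proof combines an entropy argument, which makes leafwise measures homogeneous, with the integrality of the Kontsevich--Zorich cocycle.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\cH$ be a stratum of translation surfaces of area one. It carries an action of $G=\SL_2(\R)$, in which we single out the elements
\[
a(t)=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad
u(s)=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
R_\theta=\begin{pmatrix}\cos\theta&-\sin\theta\\ \sin\theta&\cos\theta\end{pmatrix}.
\]
By Eskin--Mirzakhani--Mohammadi \cite{EM,EMM}, the closure $\cM_x$ of any orbit $Gx$ is an affine invariant submanifold, and supports a canonical $G$-invariant probability measure $m_x$. A surface $y$ is called \emph{generic for $m_x$} if
\[
\lim_{t\to+\infty}\frac1t\int_0^t f(a(t')y)\dd t'=m_x(f)\qquad\text{for all } f\in C_c(\cH).
\]

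A \emph{self-similar system} is a finite family of maps $\phi_i(s)=r_is+b_i$ on $\R$, with $0<r_i<1$ and no common fixed point, together with weights $p_i>0$ of sum one. Its \emph{self-similar measure} is the unique probability measure such that $\sigma=\sum_ip_i\,\phi_{i\star}\sigma$. No separation condition is imposed. We say that the system is \emph{of unit type} if all the $r_i$ are algebraic and
\[
\sum\nolimits_i p_i\log|r_i|_v=0
\]
for every finite place $v$ of the number field they generate.

\begin{example}
By the product formula, a system with rational ratios is never of unit type, whatever the real numbers $b_i$ and the weights. This covers the natural measure on the middle-thirds Cantor set, and on any missing digit set. If all ratios are equal to $r$, the system is of unit type exactly when $r$ is an algebraic unit. In particular, only countably many Bernoulli convolutions are of unit type.
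\end{example}

Chaika and Eskin \cite{CE} proved that for \emph{every} $x\in\cH$, the surface $R_\theta x$ is generic for $m_x$ for Lebesgue-almost every $\theta$. This paper addresses the problem of replacing Lebesgue measure by a fractal measure. It is the counterpart for translation surfaces of Mahler's problem on Diophantine approximation in the Cantor set. We obtain the following.

\begin{thm}[Genericity of self-similar directions]\label{main}
Let $\sigma$ be the self-similar measure of a system which is not of unit type. Let $\cH$ be any stratum and $x\in\cH$. Then for $\sigma$-almost every $\theta$, the surface $R_\theta x$ is generic for $m_x$.
\end{thm}

\bigskip
We review earlier work. Kerckhoff--Masur--Smillie \cite{KMS} showed that on every surface, Lebesgue-almost every direction is uniquely ergodic. Veech \cite{Veech} extended this to a class of singular measures containing the Cantor measure. Minsky--Weiss \cite{MW02,MW14} developed quantitative non-divergence, and used it to study analogues of Mahler's questions for interval exchanges. These results give recurrence of the geodesic, and do not determine its distribution.

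More is known in the homogeneous setting. For tori, Einsiedler--Fishman--Shapira \cite{EFS} proved that Cantor-typical geodesics are dense, and Simmons--Weiss \cite{SW} proved that they equidistribute, by relating them to a random walk. B\'enard--He--Zhang \cite{BHZ} established exponential equidistribution of this walk on $\SL_{d+1}(\R)/\Lambda$ for every lattice $\Lambda$. Their result applies to closed $G$-orbits in $\cH$, that is, to Veech surfaces. Theorem~\ref{main} places no restriction on the surface, on its orbit closure, or on the dimension of $\sigma$. It gives no rate.

\medskip
\noindent\emph{Other related topics.} Hochman--Shmerkin \cite{HS} prove equidistribution from fractal measures for expanding maps of the interval. Solan \cite{Solan} has announced a proof of Forni's conjecture on geodesic translates of horocycle-invariant measures.

\medskip
Theorem~\ref{main} is a special case of a statement along horocycles.

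\begin{thm}[Genericity along horocycles]\label{horo}
Let $\sigma$ be as in Theorem~\ref{main}. Let $\psi$ be a real $C^1$ function with non-vanishing derivative, defined on an open set of full $\sigma$-measure. Then for every $x\in\cH$ and $\sigma$-almost every $s$, the surface $u(\psi(s))x$ is generic for $m_x$.
\end{thm}

As in \cite{SW,BHZ}, self-similarity turns the expanded measure into a random walk. The walk is driven by
\[
\mu=\sum\nolimits_ip_i\,\delta_{g_i},\qquad g_i=a\bigl(-\tfrac12\log r_i\bigr)\,u(b_i).
\]
A probability measure $\nu$ on $\cH$ is \emph{$\mu$-stationary} if $\mu*\nu=\nu$.

\begin{thm}[Stiffness of the $\mu$-walk]\label{stiff}
Assume the system is not of unit type. Then every ergodic $\mu$-stationary probability measure on $\cH$ is $G$-invariant and affine.
\end{thm}

Eskin--Mirzakhani \cite{EM} obtain this conclusion for absolutely continuous, rotation-invariant walks. For finitely supported walks on manifolds, Brown--Eskin--Filip--Rodriguez Hertz \cite{BEFR} prove that a stationary measure is invariant, provided no invariant measurable subbundle has a negative sum of Lyapunov exponents. In the setting of \cite{EM}, such subbundles are ruled out by the subharmonicity of the Hodge norm. Subharmonicity controls averages over circles, and does not give the required inequality on a Cantor set of directions. Our argument avoids this hypothesis. It proves directly that $\nu$ is invariant under the horocycle flow, in three phases.

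In the first phase, we condition on all the data which evolve under the block-diagonal part of the Kontsevich--Zorich cocycle. Each block has a single Lyapunov exponent, so these data can be followed at a sublinear cost in entropy. After conditioning, consecutive long pieces of a trajectory are almost independent (Proposition~\ref{indep}).

In the second phase, we show that the conditioned measures along unstable leaves are volumes on orbits of unipotent groups (Proposition~\ref{homog}). The main point is that the Oseledets splitting, as far as these measures see it, does not depend on the future of the walk.

In the third phase, we show that these orbits are unions of horocycles (Proposition~\ref{saturated}). Otherwise, the translation parts of many pairs of words would be approximately a fixed polynomial function of integer monodromy matrices. Since the walk multiplies translation parts by the $r_i$, this forces the system to be of unit type.

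Several ideas have precedents. Entropy along fast foliations goes back to Ledrappier--Young \cite{LY}. Conditioning on leafwise measures in order to produce homogeneous ones appears in Katok--Spatzier \cite{KS}, Benoist--Quint \cite{BQ} and Hochman \cite{Hochman}. Unipotent affine groups acting on unstable leaves, and their linearization, are central to \cite{EM}. The third phase is in the spirit of Pisot's theorem on powers close to integers.

\begin{remark}
The arithmetic hypothesis enters only in the third phase. We do not know whether the theorems hold for systems of unit type.
\end{remark}

\noindent\textbf{Structure of the paper.} Section~\ref{sec-not} collects notations and the results we quote. Section~\ref{sec-rec} proves recurrence of the walk. Section~\ref{sec-leaf} constructs leafwise measures. The three phases occupy Sections~\ref{sec-indep}, \ref{sec-homog} and \ref{sec-inv}, and Theorem~\ref{stiff} is proved at the end of the last one. Section~\ref{sec-equi} deduces Theorems~\ref{horo} and \ref{main}.

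\section{Notations}\label{sec-not}

\noindent\textbf{Words.} For a word $w=w_0\dots w_{n-1}$, write $\phi_w=\phi_{w_0}\circ\dots\circ\phi_{w_{n-1}}$, and define $r_w,b_w$ by $\phi_w(s)=r_ws+b_w$. Set $p_w=\prod_jp_{w_j}$, $t_w=-\frac12\log r_w$ and $g_w=g_{w_{n-1}}\cdots g_{w_0}$. Then
\begin{equation}\label{cocycle}
g_w=a(t_w)u(b_w),\qquad u(s)g_w=a(t_w)u(\phi_w(s)).
\end{equation}
We put $\tau=\sum_ip_it_i>0$. The \emph{digits} $\omega_n$ are independent with law $(p_i)$, and $\omega|n$ is the word $\omega_0\dots\omega_{n-1}$. The variable $s_n=\lim_{j}\phi_{\omega_n}\circ\dots\circ\phi_{\omega_{n+j}}(0)$ has law $\sigma$.

The measure $\sigma$ is H\"older regular, see \cite[Proposition 2.2]{FL} or \cite[Proposition 4.2]{BHZ}. As $b_{\omega|n}$ converges to $s_0$ exponentially fast, there is $c>0$ such that for every interval $I$,
\begin{equation}\label{holder}
\sigma(I)\ll|I|^c,\qquad \PP(b_{\omega|n}\in I)\ll|I|^c+e^{-cn}.
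\end{equation}

\medskip
\noindent\textbf{Strata.} As in \cite{EM}, we replace $\cH$ by a finite cover which is a manifold; this does not affect our statements. The real and imaginary parts of the period map are classes $\alpha,\beta$ in the real relative cohomology of the surface. They span the \emph{tautological plane}, and the area is their intersection number $\langle\alpha,\beta\rangle$. The element $a(t)u(s)$ sends $(\alpha,\beta)$ to $(e^t(\alpha+s\beta),e^{-t}\beta)$.

\begin{fact}[{\cite[Theorem 1.4]{EM}, \cite[Theorem 2.1, Proposition 2.16]{EMM}}]\label{magic}
An ergodic probability measure for the group $\{a(t)u(s)\}$ is $G$-invariant and affine. Every $G$-orbit closure is the support of a unique affine measure, and there are countably many of them.
\end{fact}

The cone over an affine invariant submanifold is closed. Near each of its points, it is a finite union of linear sheets $\R^2\otimes V'$ in period coordinates, where $V'$ contains the tautological plane.

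\medskip
\noindent\textbf{Norms.} For a real or complex relative class $v$ on a surface $y$, set $\|v\|_y=\sup_\gamma|v(\gamma)|/|\gamma|_y$, where $\gamma$ runs over saddle connections. This defines a complete Finsler metric $\dist$ on the stratum of surfaces of all areas \cite[\S2.2.2]{AGY}. By definition, an element $g\in G$ is $\|g\|^2$-Lipschitz, and changes the norm of a real class by a factor at most $\|g\|$. Along a path of length $\ell$, norms change by a factor at most $e^\ell$ \cite[Proposition 5.5]{AG}. Hence, if $\|v\|_y\le1/2$, the straight segment from $y$ to $y+v$ exists and has length at most $2\|v\|_y$.

\medskip
\noindent\textbf{Entropy.} We write $\Ent$ for entropy and $\Inf$ for mutual information. A \emph{copy over} a $\sigma$-algebra $\cG$ is a conditionally independent copy given $\cG$. We use two standard inequalities. If $Y^1,\dots,Y^M$ are independent given $(Z,\cG)$, then
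\begin{equation}\label{subadd}
\Inf(Y^1,\dots,Y^M;Z\mid\cG)\le\sum\nolimits_l\Inf(Y^l;Z\mid\cG).
\end{equation}
If a set $E$ has measure at most $\delta$ for the product of the laws of $Y$ and $Z$, then
\begin{equation}\label{transfer}
\PP\bigl((Y,Z)\in E\bigr)\le\frac{\Inf(Y;Z)+\log2}{\log(1/\delta)}.
\end{equation}

\begin{lemma}[Decoding]\label{decode}
Let $X$ be a discrete variable of finite entropy, $Y$ a variable in a separable metric space, and $\cG$ a $\sigma$-algebra. For every $\eps>0$ there is $\delta>0$ with the following property. Any variable $Y'$, defined on any extension of the probability space, with $\PP(\dist(Y,Y')>\delta)\le\delta$ satisfies
\[
\Ent(X\mid Y',\cG)\le\Ent(X\mid Y,\cG)+\eps.
\]
\end{lemma}

\begin{proof}
Choose a finite partition $\mathcal Q$ whose boundaries are null for the law of $Y$, and such that $\Ent(X\mid\mathcal Q(Y),\cG)\le\Ent(X\mid Y,\cG)+\eps/2$. If $\delta$ is small, then $\mathcal Q(Y')=\mathcal Q(Y)$ with probability close to one. By Fano's inequality, $\Ent(\mathcal Q(Y)\mid Y')\le\eps/2$.
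\end{proof}

\noindent\textbf{Asymptotic notations.} Implicit constants, and the positive constants $c,C$, may depend on the stratum, the system, the function $\psi$ and the stationary measure at hand. For random quantities, $o(\cdot)$ refers to convergence in probability unless stated otherwise. We abbreviate $(X_j)_{m\le j<n}$ to $X_{[m,n)}$.

\section{Recurrence of the walk}\label{sec-rec}

We set up the walk which will be used to prove Theorem~\ref{horo}, and show that it does not escape to infinity.

After conjugating the system by a translation, we may assume $0\in\supp\sigma$. Almost every point lies in a cylinder whose convex hull is contained in the domain of $\psi$. Replacing $\psi$ by $\psi\circ\phi_w$, we may thus assume that $\psi$ is defined on the convex hull of $\supp\sigma$. Fix $x\in\cH$ and set
\[
y_n=a(t_{\omega|n})\,u(\psi(b_{\omega|n}))\,x,\qquad
\psi_n(s)=\frac{\psi(\phi_{\omega|n}(s))-\psi(b_{\omega|n})}{r_{\omega|n}}.
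\]
The maps $\psi_n$ are uniformly bi-Lipschitz, and converge uniformly to $s\mapsto\psi'(s_0)s$. By \eqref{cocycle}, writing $w=\omega_n\dots\omega_{n+j-1}$,
\begin{equation}\label{walk}
y_{n+j}=a(t_w)u(\psi_n(b_w))y_n,\qquad
a(t_{\omega|n}+t)u(\psi(s_0))x=a(t)u(\psi_n(s_n))y_n.
\end{equation}
Let $\mu^\omega$ be the measure associated to the system with the same ratios and weights, and with translations $\psi'(s_0)b_i$.

\begin{proposition}[Recurrence]\label{rec}
Almost surely, the measures $\frac1N\sum_{n<N}\delta_{y_n}$ form a tight family, and all their limit points are $\mu^\omega$-stationary.
\end{proposition}

In this section, lengths are measured with the supremum norm, and $\sys(y)$ is the length of the shortest saddle connection on $y$. We quote the combinatorial step in the non-divergence theorem of Minsky--Weiss.

\begin{fact}[{\cite[Proposition 6.1, Lemma 6.2 and the proof of Theorem 6.3]{MW02}}]\label{isolated}
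There is an integer $M$, depending only on $\cH$, such that any family of pairwise non-crossing saddle connections has at most $M$ members, and the following holds. If $\eta\le1/M$ and $\sys(y)\le\eta^{M+1}$, then for some $2\le j\le M+1$, there is a saddle connection of length at most $\eta^j$ which crosses none of length at most $\eta^{j-1}/M$.
\end{fact}

We adapt their covering argument to $\sigma$, which need not be doubling.

\begin{lemma}\label{nondiv}
Let $\sigma'=\psi_{n\star}\sigma$. If $t\geq 0$ and $e^t\sys(y)\ge1$, then for all $\eps>0$,
\[
\sigma'\{s:\sys(a(t)u(s)y)\le\eps\}\ll\eps^c.
\]
\end{lemma}

\begin{proof}
We first observe that for concentric intervals $I\subseteq I'$ with $|I'|\ll1$,
\begin{equation}\label{decay}
\sigma'(I)\ll(|I|/|I'|)^c\,\sigma'(I').
\end{equation}
Indeed, assume $|I|\le|I'|/2$, and cut $\sigma'$ into images of cylinders with $r_w$ comparable to $|I'|$ and diameter at most $|I'|/4$. Each piece meeting $I$ lies in $I'$, and \eqref{holder} applies to it.

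Write $\eps=\eta^{M+1}$, with $\eta$ small, and fix $j$. Call a saddle connection $\gamma$ \emph{marked} if it is as in Fact~\ref{isolated} on $a(t)u(s_\gamma)y$, for this $j$ and some $s_\gamma\in\supp\sigma'$. If $(h,v)$ is its holonomy on $y$, its length on $a(t)u(s)y$ is $\max(e^t|h+sv|,e^{-t}|v|)$. Let $I_\gamma\subseteq I'_\gamma$ be the sets of $s$ for which this length is at most $\eta^j$ and $\eta^{j-1}/M$ respectively. They are concentric intervals with ratio $M\eta$. Since $e^t\max(|h|,|v|)\ge1$ and $s_\gamma$ is bounded, we have $e^t|v|\gg1$, hence $|I'_\gamma|\ll1$.

Suppose $s\in I'_\gamma\cap I'_{\gamma'}$ and $s\le s_\gamma\le s_{\gamma'}$. Then $s_\gamma\in I'_{\gamma'}$, so $\gamma$ and $\gamma'$ do not cross. The same holds with the inequalities reversed. Every point therefore lies in at most $2M$ of the intervals $I'_\gamma$. By \eqref{decay}, $\sum_\gamma\sigma'(I_\gamma)\ll\eta^c$. Summing over $j$ concludes the proof.
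\end{proof}

\begin{proof}[Proof of Proposition~\ref{rec}]
Set $h=1+\log^+(1/\sys)$. Define stopping times by $n_0=0$, $h_l=h(y_{n_l})$, and
\[
n_{l+1}=\min\{n:t_{\omega|n}\ge t_{\omega|n_l}+h_l\}.
\]
By \eqref{walk}, $y_{n_{l+1}}$ differs from $a(h_l)u(\psi_{n_l}(s_{n_l}))y_{n_l}$ by a bounded element of $G$. Lemma~\ref{nondiv} shows that $h_{l+1}$ has a uniform exponential tail given the digits before time $n_l$. Moreover $n_{l+1}-n_l\ll h_l$, and $h(y_n)\ll h_l$ for $n_l\le n<n_{l+1}$. By the law of large numbers for martingales, the upper density of $\{n:h(y_n)>CK\}$ is almost surely at most a constant times
\[
\limsup_N\frac1N\sum_{l<N}h_l\mathbf 1_{h_l>K}\ll e^{-cK}.
\]
This proves tightness. For $f\in C_c(\cH)$, \eqref{walk} gives $\E[f(y_{n+1})\mid\omega|n]=\mu^\omega*\delta_{y_n}(f)+o(1)$ almost surely. The same law of large numbers yields stationarity.
\end{proof}

\section{Leafwise measures}\label{sec-leaf}

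From here to the end of Section~\ref{sec-inv}, we fix an ergodic $\mu$-stationary probability measure $\nu$. In this section we encode the walk by a process of finite entropy, and construct measures along unstable leaves.

Let $\PP$ be the stationary law on trajectories $z=(\omega_n,x_n)_{n\in\Z}$, where $x_{n+1}=g_{\omega_n}x_n$ and $x_0$ has law $\nu$. It is ergodic for the shift $T$. For any random object $Y_0$ we write $Y_n=Y_0\circ T^n$, and we use the same convention for $\sigma$-algebras. The future digits $\omega_{\ge0}$ are independent of the $\sigma$-algebra $\cX_0$ generated by $(\omega_{<0},x_0)$.

\subsection{The cocycle}
Choose a small ball $B$, centered in $\supp\nu$ and relatively compact in a period chart. For almost every choice of the radius, the $\delta$-neighborhood of $\partial B$ has measure $O(\delta)$. By the Borel--Cantelli lemma we then have, almost surely,
\begin{equation}\label{boundary}
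\dist(x_{-n},\partial B)\ge e^{-o(n)}\qquad(n\to+\infty).
\end{equation}

We identify the relative cohomology of $x_n$ with $V=\R^d$, and its integral lattice with $\Z^d$, as follows. If $x_n\in B$, we use the chart. Otherwise we transport the identification used at time $n-1$. Let $A_{n,n'}\in\GL_d(\Z)$ be the resulting transition matrix from time $n$ to time $n'$, and let $\alpha_n,\beta_n\in V$ be the coordinates of $x_n$. With $w=\omega_n\dots\omega_{n'-1}$, we have
\[
\beta_{n'}=e^{-t_w}A_{n,n'}\beta_n,\qquad\alpha_{n'}=\Theta_{n,n'}(\alpha_n),\qquad\text{where }\ \Theta_{n,n'}(v)=e^{t_w}A_{n,n'}(v+b_w\beta_n).
\]
Set $\xi_n=\alpha_n+s_n\beta_n$. Then $\xi_{n'}=e^{t_w}A_{n,n'}\xi_n$ and $\langle\xi_n,\beta_n\rangle=1$.

The matrix $A_{-1,0}$ is the identity unless $x_0\in B$. In that case $\log\|A_{-1,0}^{\pm1}\|$ is at most a constant times the time elapsed since the previous visit to $B$. By Kac's lemma it is integrable. Hence the variable
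\[
X_0=\bigl(\omega_0,\ A_{0,1},\ \mathbf 1_B(x_1)\bigr)
\]
has finite entropy. Going back to the last visit to $B$, we see that
\begin{equation}\label{inject}
(X_{<0},\alpha_0,\beta_0)\ \text{ determines }\ x_0.
\end{equation}

\begin{lemma}[Exponents]\label{exponents}
The Lyapunov exponents of $A$ are $\tau=\lambda_1>\dots>\lambda_{k+1}=-\tau$ for some $k\geq1$. The two extreme exponents are simple, with Oseledets spaces $\R\beta_0$ and $\R\xi_0$.
\end{lemma}

\begin{proof}
Looking at the visits to $B$, we see that $\beta_0$ and $\xi_0$ have exponents $\tau$ and $-\tau$. The map $(z,t)\mapsto a(t)u(s_0)x_0$ sends the suspension of $T$ under the roof $t_{\omega_0}$ to an ergodic invariant measure of the Teichm\"uller flow. For any such measure, the exponents on the symplectic complement of the tautological plane in absolute cohomology lie in $(-1,1)$, by Forni \cite[Corollary 2.2]{Forni}. The monodromy on the kernel of the projection to absolute cohomology is finite.
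\end{proof}

Let $0=F^0\subset F^1\subset\dots\subset F^{k+1}=V$ be the fast flag at time $0$, so that $F^i$ is the sum of the first $i$ Oseledets spaces. It is a function of $X_{<0}$. We have $F^1=\R\beta_0$ and $F^k=\{v:\langle v,\beta_0\rangle=0\}$. The linear part of $\Theta$ has exponent $\chi_i=\tau+\lambda_i$ on $F^i/F^{i-1}$, and $\chi_i>0$ for $i\le k$.

\subsection{Admissible \texorpdfstring{$\sigma$}{sigma}-algebras}
We call $\cG_0$ \emph{admissible} if it is contained in $\cX_0$, makes $(X_{<0},\beta_0)$ measurable, and satisfies $\cG_1=\cG_0\vee X_0$. Setting $h(\cG)=\Ent(X_0\mid\cG_0)$, we then have
\[
\Ent(X_{[0,n)}\mid\cG_0)=n\,h(\cG).
\]
Moreover $\cG_n$ increases to the full $\sigma$-algebra. Indeed, $X_{\ge0}$ determines $s_0$ and $\R\xi_0$, hence together with $\beta_0$ it determines $\alpha_0$.

Let $\Pi_0\subseteq\alpha_0+F^k$ be the set of values of $\alpha_0(z')$, where $z'$ runs over all trajectories having the same $(X_{<0},\beta_0)$ as $z$.

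\begin{proposition}[Leafwise measures]\label{leaf}
Almost surely, the sets $\Theta_{-n,0}\Pi_{-n}$ increase with $n$, and every compact subset of $\alpha_0+F^k$ is contained in one of them.

For each admissible $\cG_0$, there is a $\cG_0$-measurable Radon measure $\rho_0$ on $V$, carried by $\alpha_0+F^k$, such that $\rho_0|_{\Pi_0}$ is the law of $\alpha_0$ given $\cG_0$, and $\rho_1$ is proportional to $(\Theta_{0,1})_\star\rho_0$.
\end{proposition}

\begin{proof}
The sets clearly increase. Let $v\in F^k$, and let $v_{-n}$ be its preimage by the linear part of $\Theta_{-n,0}$. Since $\chi_k>0$, we have $\|v_{-n}\|_{x_{-n}}\le C(z)e^{-cn}\|v\|$. If $v$ is small, then by \eqref{boundary} the segments from $x_{-n}$ to $x_{-n}+v_{-n}$ exist and avoid $\partial B$ for all $n\ge0$. Their endpoints form a trajectory with the same $(X_{<0},\beta_0)$ as $z$. So $\Pi_0$ is a neighborhood of $\alpha_0$ in $\alpha_0+F^k$. Poincar\'e recurrence and backward contraction give the first claim.

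Let $z'$ have the same $X_{<-n}$, $\beta_{-n}$ and $\omega_{[-n,0)}$ as $z$. By \eqref{inject} at time $-n$, it has the same $X_{[-n,0)}$ if and only if $\Theta_{-n,0}(z)\alpha_{-n}(z')\in\Pi_0(z)$. Also, $\omega_{[-n,0)}$ is independent of $\cX_{-n}$. Hence the law of $\alpha_0$ given $\cG_0$ is obtained by pushing the law of $\alpha_{-n}$ given $\cG_{-n}$ by $\Theta_{-n,0}$, restricting to $\Pi_0$, and normalizing. These pushed measures are therefore compatible up to scalars as $n$ varies. They glue to a measure $\rho_0$, which is locally finite by the first claim.
\end{proof}

\section{Asymptotic independence}\label{sec-indep}

We construct an admissible $\sigma$-algebra $\cF_0$ which contains all the data moved by the graded cocycle, and show that it gives little information on the remote future.

Let $d_i=\dim F^i/F^{i-1}$. Choose isometries $F^i/F^{i-1}\to\R^{d_i}$ depending measurably on $X_{<0}$. Consider the matrix group $L=\R_{>0}\times\prod_i\GL_{d_i}(\R)$. Let $c_{n,n'}\in L$ consist of $e^{t_w}$, with $w=\omega_n\dots\omega_{n'-1}$, and of the maps induced by $A_{n,n'}$ on the graded pieces. It is a function of $X_{<n'}$.

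Let $\zeta\in L$ be the central element with entries $e^\tau$ and $e^{\lambda_i}\mathrm{Id}$. Write $|g|=\log\max(\|g\|,\|g^{-1}\|)$. Each block has a single exponent, so by Kingman's theorem,
\begin{equation}\label{tempered}
|c_{0,n}\zeta^{-n}|=o(n)\quad\text{almost surely and in }L^1.
\end{equation}

\begin{definition}
A \emph{shape} is an $\cX_0$-measurable variable $S_0$, with values in a separable metric space on which $L$ acts continuously, such that $S_1=c_{0,1}S_0$ almost surely.
\end{definition}

A countable product of shapes is a shape. Hence there is a shape $S_0$ such that every shape is almost surely a function of $S_0$. We fix it, and let $\cF_0$ be the $\sigma$-algebra generated by $(X_{<0},S_0)$. The coordinate of $\beta_0$ in $F^1\simeq\R$ is a shape, so $\cF_0$ is admissible.

\begin{proposition}[Asymptotic independence]\label{indep}
For every integer $K\geq1$, as $m\to+\infty$,
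\[
\Inf\bigl(\cF_m\,;X_{[m,m+Km)}\mid\cF_0\bigr)=o(m).
\]
\end{proposition}

\begin{proof}
Put $n=Km$ and $h=h(\cF)$. Since $\Ent(X_{[m,m+n)}\mid\cF_m)=nh$, it suffices to show
\begin{equation}\label{goal}
\Ent(X_{[m,m+n)}\mid S_0)\le nh+o(m).
\end{equation}
We will follow $S_j$ approximately, using a code of small entropy.

Let $\eps>0$. Choose $q$ with $\Ent(X_0\mid X_{[-q,0)},S_0)\le h+\eps$. Let $\delta$ be given by Lemma~\ref{decode} for this conditional entropy, with $Y=S_0$. Choose a neighborhood $O$ of the identity in $L$ such that, with probability at least $1-\delta/3$, the set $O^2S_0$ lies within distance $\delta$ of $S_0$.

Let $\ell$ be a large integer, and $O_\ell=\{g\in L:\|g^{\pm1}-1\|\le e^{-\eps\ell}\}$. By \eqref{tempered}, with probability at least $1-\delta/3$,
\begin{equation}\label{conj}
c_{0,j}\,O_\ell\,c_{0,j}^{-1}\subseteq O\quad\text{for all }0\le j\le\ell.
\end{equation}
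Let $\Gamma\subset L$ be maximal among the sets such that $g'g^{-1}\notin O_\ell$ for distinct $g,g'\in\Gamma$. Then $L=O_\ell\Gamma$. For any $j$ and $u\geq0$, at most $e^{C(u+\eps\ell+1)}$ elements $g\in\Gamma$ satisfy $|g\zeta^{-j}|\le u$. Therefore any $\Gamma$-valued variable $e$ satisfies
\[
\Ent(e)\ll\E|e\zeta^{-j}|+\eps\ell+1.
\]

Set $n_a=m+a\ell$ for $0\le a\le n/\ell$. Choose successively $e_0,e_1,\ldots\in\Gamma$ such that
\[
e_a\cdots e_0\in O_\ell\,c_{0,n_a}.
\]
For $a\ge1$ we have $e_a\in O_\ell\,c_{n_{a-1},n_a}O_\ell$. By \eqref{tempered}, $\Ent(e_a)\ll\eps\ell$ if $\ell$ is large enough, while $\Ent(e_0)=o(m)$. The whole code $e=(e_a)_a$ thus has entropy $O(\eps n)+o(m)$.

Now let $n_a\le j<n_{a}+\ell$. The matrix $c_{n_a,j}$ is a function of $X_{<j}$. So there are $q'\ge q$, independent of $m$ and $j$, and a function $\hat c$ of $X_{[j-q',j)}$, such that $\hat c\in O\,c_{n_a,j}$ with probability at least $1-\delta/3$. By \eqref{conj}, the variable $\hat c\,e_a\cdots e_0S_0$ is within distance $\delta$ of $S_j$ with probability at least $1-\delta$. Lemma~\ref{decode} gives, for $j\ge m+q'$,
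\[
\Ent(X_j\mid X_{[m,j)},e,S_0)\le h+2\eps.
\]
Summing over $j$ and adding $\Ent(e)$, we bound the left-hand side of \eqref{goal} by $nh+O(\eps n)+o(m)$. As $\eps$ is arbitrary, the proof is complete.
\end{proof}

\section{Homogeneity of leafwise measures}\label{sec-homog}

Let $N_0$ be the group of affine maps of $V$ whose linear part preserves the fast flag and acts trivially on each $F^i/F^{i-1}$. It is unipotent. Let $Z$ be an orbit of a connected closed subgroup of $N_0$. Like every orbit of a real unipotent group, $Z$ is a smooth real algebraic set. The graded space associated to $T_vZ$ is a subspace of $\bigoplus_iF^i/F^{i-1}$ which does not depend on $v\in Z$. A Lebesgue measure on this subspace defines a measure $\vol_Z$ on $Z$, and \emph{every element of $N_0$ which preserves $Z$ preserves $\vol_Z$}.

For $0\le i\le k$, let $\cG^i_0$ be generated by $\cF_0$ and the coset $\alpha_0+F^i$. These $\sigma$-algebras are admissible, with $\cG^0_0=\cX_0$ and $\cG^k_0=\cF_0$. Let $\rho^i_0$ be the corresponding leafwise measures.

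\begin{proposition}[Homogeneity]\label{homog}
For $0\le i\le k$, almost surely, $\rho^i_0$ is a multiple of $\vol_{Z^i_0}$, where $Z^i_0$ is the orbit of $\alpha_0$ under a connected closed subgroup of $N_0$.
\end{proposition}

We argue by induction. The measure $\rho^0_0$ is a Dirac mass. Fix $1\le i\le k$, and assume the proposition for $i-1$. We abbreviate $\cG=\cG^i$ and $\cG^-=\cG^{i-1}$, and write $\bar\alpha_0$ for the class of $\alpha_0$ modulo $F^{i-1}$. Thus $\cG^-_0=\cG_0\vee\bar\alpha_0$.

\subsection{Nearby points carry little information on the future digits}

\begin{lemma}\label{sample}
Let $z'$ be a copy of $z$ over $\cG_n$, and $P=\bar\alpha_0(z')$. Then
\[
\Inf(P\,;\omega_{\ge0}\mid\cX_0)=o(n).
\]
\end{lemma}

\begin{proof}
Set $\Delta=h(\cG)-h(\cG^-)$. Given $\cG_n$, the variable $P$ is independent of $z$ and distributed as $\bar\alpha_0$. Hence
\[
\Inf(P;\cX_0\mid\cG_0)+\Inf(P;\omega_{\ge0}\mid\cX_0)=\Inf(P;z\mid\cG_0)=\Inf(\bar\alpha_0;X_{[0,n)}\mid\cG_0)=n\Delta.
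\]
It remains to show that the first term is at least $n\Delta-o(n)$.

Let $\tilde z$ be a copy of $z$ over $\cX_0$, independent of $(z,z')$ given $\cX_0$. We mark the objects attached to $\tilde z$ with a tilde. Fix $\eps>0$. The difference $P-\bar\alpha_0$ belongs to $F^i/F^{i-1}$, and its image at time $n$ along $z$ has a law independent of $n$. So it has norm at most $e^{-\chi_in+o(n)}$. Its image at time $j$ along $\tilde z$ has norm at most $e^{-\chi_i(n-j)+o(n)}$. This tends to zero in probability, uniformly for $j\le(1-\eps)n$.

For such $j$, the pair $(P,\tilde\cG_j)$ therefore determines $\tilde\alpha_j$ modulo the fast space of index $i-1$, up to an error tending to zero. Lemma~\ref{decode} gives $\Ent(\tilde X_j\mid\tilde\cG_j,P)\le h(\cG^-)+o(1)$. By the data processing inequality and the chain rule,
\[
\Inf(P;\cX_0\mid\cG_0)\ge\sum_{j<(1-\eps)n}\Inf(P;\tilde X_j\mid\tilde\cG_j)\ge(1-\eps)n\Delta-o(n).\qedhere
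\]
\end{proof}

\subsection{Rigidity of the Oseledets splitting}
Define the \emph{frame} $\kappa_0:\bigoplus_j\R^{d_j}\to V$ as the affine isomorphism which sends $0$ to $\alpha_0$, and whose linear part maps $\R^{d_j}$ onto the $j$-th Oseledets space, compatibly with the chosen identification of $F^j/F^{j-1}$. Let $(e^t,g)\in L$ act on $\bigoplus_j\R^{d_j}$ by $e^tg$. Then
\begin{equation}\label{frame}
\Theta_{0,n}\,\kappa_0=\kappa_n\,c_{0,n}.
\end{equation}
The frame depends on the future digits. The next lemma says that $\rho^i_0$ does not detect this dependence.

\begin{lemma}\label{flag}
Let $\tilde z$ be a copy of $z$ over $\cX_0$. Almost surely, $\tilde\kappa_0\kappa_0^{-1}$ preserves $\rho^i_0$.
\end{lemma}

\begin{proof}
\emph{Step 1: linearization.} By ergodicity, there are constants $D,e$ such that $Z^{i-1}_0$ is cut out by the polynomials of degree at most $D$ vanishing on it, and these form a space of dimension $e$. Let $\cE$ be the $e$-th exterior power of the space of polynomials of degree at most $D$ on $V$. The affine group acts linearly on $\cE$. The variety $Z^{i-1}_0$ is encoded by a $\cG_0^-$-measurable line $Q_0\subset\cE$, and $Q_1=\Theta_{0,1}Q_0$.

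Decompose the representation into eigenspaces of $\zeta$, and transport by $\kappa_0$. By \eqref{frame} and \eqref{tempered}, this gives an equivariant splitting $\cE=\bigoplus_\lambda\cE^\lambda_0$, where $\Theta$ has the single exponent $\lambda$ on $\cE^\lambda_0$. The map $\tilde\kappa_0\kappa_0^{-1}$ belongs to $N_0$ and fixes $\alpha_0$. Hence it sends $\cE_0^\lambda$ to $\tilde\cE_0^\lambda$, preserves the fast filtration $\cE_0^{\ge\lambda}$, and acts trivially on its graded pieces.

Let $\cV_0$ be the smallest subspace which contains $Q_0$ almost surely given $\cG_0$. We have $\cV_1\subseteq\Theta_{0,1}\cV_0$, with equality since the dimensions have the same law. By Oseledets' theorem, $\cV_0$ is the direct sum of the spaces $\cV_0\cap\cE_0^\lambda$. For the same reason $Q_0\subset\cE^{\lambda_*}_0$ for a constant $\lambda_*$. Let $\Sigma_0=(\cV_0\cap\cE_0^{\le\lambda})_\lambda$ be the slow flag of $\cV_0$.

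\medskip
\emph{Step 2: the flag $\Sigma_0$ is $\cX_0$-measurable.} Otherwise, there is $\ell$ such that
\[
\eta:=\Inf(\Sigma_0;\omega_{[0,\ell)}\mid\cX_0)>0.
\]
Let $z^1,\dots,z^M$ be independent copies of $z$ over $\cG_n$, and set $\mathbf P=(\bar\alpha_0(z^l))_{l\le M}$. The joint law of $T^nz,T^nz^1,\dots,T^nz^M$ does not depend on $n$. The lines $Q_n(z^l)$ span $\cV_n$ outside an event of probability $\eps_M$, where $\eps_M\to0$ as $M\to+\infty$.

For $j\le n/2$, choose unit vectors $v^l_j\in Q_j(z^l)$, and consider the ellipsoid
\[
\Bigl\{\sum\nolimits_la_lv^l_j:\sum\nolimits_la_l^2\le1\Bigr\}\subset\cV_j.
\]
It is determined by $(\mathbf P,\cX_j)$, because $Q_0(z^l)$ is a function of $(\cG_0,\bar\alpha_0(z^l))$. Each vector $\Theta_{j,n}v^l_j$ has norm $e^{\lambda_*(n-j)+o(n)}$. So, on the spanning event, the image of the ellipsoid at time $n$ agrees with a ball of radius $e^{\lambda_*(n-j)}$ in $\cV_n$, up to a factor $e^{o(n)}$. Pulling back, we see that the ellipsoid agrees, up to such a factor, with the sum of the balls of radius $e^{(\lambda_*-\lambda)(n-j)}$ in the spaces $\cV_j\cap\cE^\lambda_j$. The flag spanned by its longest principal axes is therefore at distance $o(1)$ from $\Sigma_j$, uniformly in $j\le n/2$.

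Fix $M$ large. By Lemma~\ref{decode}, for large $n$ and all $j\le n/2$,
\[
\Inf(\mathbf P;\omega_{[j,j+\ell)}\mid\cX_j)\ge\eta/2.
\]
Since $\cX_j=\cX_0\vee\omega_{[0,j)}$, summing over multiples $j$ of $\ell$ gives $\Inf(\mathbf P;\omega_{\ge0}\mid\cX_0)\ge\eta n/(4\ell)$. This contradicts \eqref{subadd} and Lemma~\ref{sample}.

\medskip
\emph{Step 3: conclusion.} The fast and slow flags of $\cV_0$ are now the same for $z$ and $\tilde z$, and so is the splitting of $\cV_0$. By Step 1, $\tilde\kappa_0\kappa_0^{-1}$ fixes $\cV_0$ pointwise. For every $n$, we have $\cV_0=\Theta_{-n,0}\cV_{-n}$. So this map preserves the variety $\Theta_{-n,0}Z^{i-1}_{-n}(z')$ for almost every $z'$ in the $\cG_{-n}$-atom of $z$. Being in $N_0$, it also preserves the volume on that variety.

By Proposition~\ref{leaf} and the induction hypothesis, $\rho^i_0$ coincides on $\Theta_{-n,0}\Pi_{-n}$ with an integral of these volumes. As every compact subset of $\alpha_0+F^k$ lies in one of the sets $\Theta_{-n,0}\Pi_{-n}$, the lemma follows.
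\end{proof}

\begin{proof}[Proof of Proposition~\ref{homog}]
Let $S'_0$ be the class of $(\kappa_0^{-1})_\star\rho^i_0$ modulo positive scalars. It lies in the space of Radon measures whose support contains $0$, modulo scalars. With the weak-$*$ topology this space is separable and metrizable, and $L$ acts continuously on it. By \eqref{frame}, $S'_1=c_{0,1}S'_0$. By Lemma~\ref{flag}, $S'_0$ is $\cX_0$-measurable. Thus $S'_0$ is a shape, and so it is $\cF_0$-measurable.

Let $z'$ be a copy of $z$ over $\cG_0$. The two trajectories have the same $\rho^i_0$ and the same $S'_0$. Hence $\kappa_0(z')\kappa_0(z)^{-1}$ belongs to the closed subgroup $N'\subseteq N_0$ which preserves $\rho^i_0$ up to scalars, and it sends $\alpha_0(z)$ to $\alpha_0(z')$. It follows that $\rho^i_0|_{\Pi_0}$ is carried by a single $N'$-orbit. This orbit is a countable union of orbits of the identity component of $N'$. On each of them, $\rho^i_0$ has a positive continuous density with respect to the volume.

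Now let $z'$ be a copy of $z$ over $\cG_n$. Consider the event that $\alpha_0(z)$ and $\alpha_0(z')$ lie in the same orbit of the identity component, and the ratio of the densities at these two points on this event. Applying $\Theta_{0,n}$ shows that their joint law does not depend on $n$. On the other hand, $\cG_n$ increases to the full $\sigma$-algebra. So for every real random variable $Y$, the difference $Y(z')-Y(z)$ tends to zero in probability. The event therefore has probability one, and the ratio equals one.

Taking $n=0$, we find that $\rho^i_0$ agrees on $\Pi_0$ with a multiple of the volume on a single connected orbit. The same holds at every time $-n$. Proposition~\ref{leaf} then completes the induction step.
\end{proof}

\section{From homogeneity to invariance}\label{sec-inv}

We now assume that the system is not of unit type. The main result of this section is the following.

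\begin{proposition}[Horocycle saturation]\label{saturated}
Almost surely, $Z^k_0+\R\beta_0=Z^k_0$.
\end{proposition}

Fix $D\ge1$. For $\xi\in V$ and $s\in\R$, set
\[
\mathbf v(\xi,s)=\xi^{\otimes D}\otimes(1,s,\dots,s^D)\in V^{\otimes D}\otimes\R^{D+1}.
\]
Pairs $(A,\phi)$, with $A\in\GL(V)$ and $\phi$ an invertible affine map of $\R$, act linearly on this space in such a way that $(A,\phi)\mathbf v(\xi,s)=\mathbf v(A\xi,\phi(s))$. We write $[A,b]$ for the pair in which $\phi$ is the translation by $b$.

Let $W_0$ be the smallest subspace which contains $\mathbf v(\xi_0,s_0)$ almost surely given $\cF_0$. As for $\cV_0$ above, comparing dimensions gives
\begin{equation}\label{Wequiv}
W_n=(A_{0,n},\phi_{\omega|n}^{-1})\,W_0.
\end{equation}
Our aim is to show that $W_0$ is invariant under all $[\mathrm{Id},b]$. We measure the distance between subspaces by the operator norm of the difference of their orthogonal projections.

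\subsection{Approximate symmetries}
For $u\ge1$, fix a partition of the Grassmannian into $e^{O(u)}$ cells of diameter at most $e^{-u}$, such that any ball of radius $e^{-u}$ meets boundedly many cells. Let $\{W\}_u$ be the cell containing $W$. In this section, constants may also depend on $D$.

\begin{lemma}\label{small}
For every $K\geq1$, we have $\Ent(\{W_m\}_{Km}\mid\cX_0)=o(m)$.
\end{lemma}

\begin{proof}
Let $n=K'm$ with $K'$ a large integer. Let $z^1,\dots,z^M$ be independent copies of $z$ over $\cF_m$, and set $Y=(X_{[m,m+n)}(z^l))_{l\le M}$. By \eqref{subadd} and Proposition~\ref{indep},
\[
\Inf(\cF_m;Y\mid\cF_0)=o(m).
\]

The block $X_{[m,m+n)}$ determines $s_m$ up to an error $e^{-cn}$. With probability tending to one, it also determines the line $\R\xi_m$ up to $e^{-cn}$. Indeed, the last exponent is simple, so the most contracted direction of $A_{m,m+n}$ converges exponentially fast to that line.

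The vectors $\mathbf v(\xi_m,s_m)(z^l)$ have a joint law independent of $m$. They span $W_m$ outside an event of probability $\eps_M$, with $\eps_M\to0$. If $K'$ is large in terms of $K$, then $Y$ determines $W_m$ up to $e^{-Km}$ with probability at least $1-\eps_M-o(1)$. Hence $\Ent(\{W_m\}_{Km}\mid Y)\ll\eps_MKm+o(m)$. The same bound follows for $\Ent(\{W_m\}_{Km}\mid\cF_0)$. Since $M$ is arbitrary and $\cF_0\subseteq\cX_0$, we are done.
\end{proof}

\begin{lemma}[Approximate symmetries]\label{loops}
Fix $J,K\ge1$. For each $m$, let $n_0,\dots,n_J\geq0$ be integers. With probability tending to one as $m\to+\infty$, there exist $b\in\R$ and $B_0,\dots,B_J\in\GL_d(\Z)$ such that $e^{-m}\le|b|\ll1$, $\|B_j^{\pm1}\|\le e^{4\tau m}$, and
\[
\dist\bigl([B_j,b]\,W_{n_j},W_{n_j}\bigr)\le e^{-Km}\qquad(0\le j\le J).
\]
\end{lemma}

\begin{proof}
Let $w$ be a word of length $m$ with law $(p_w)$, independent of $z$. Restart the walk at time $n_j$ using the digits of $w$. Let $A^j(w)$ be the resulting transition matrix, and set
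\[
W^j(w)=(A^j(w),\phi_w^{-1})\,W_{n_j}.
\]
Let $K'$ be large. The \emph{label} of $w$ consists of $r_w$ and the cells $\{W^j(w)\}_{K'm}$ for $0\le j\le J$. The variable $r_w$ takes $m^{O(1)}$ values. By Lemma~\ref{small} and stationarity, the label has entropy $o(m)$ given $z$.

Let $w'$ be a copy of $w$ over $z$ and the label. Then $w'$ has the same label as $w$, the pair $(z,w')$ has the same law as $(z,w)$, and $\Inf(w;w')=o(m)$. By \eqref{holder} and \eqref{transfer}, the number $b=b_w-b_{w'}$ satisfies $|b|\ge e^{-m}$ with probability tending to one. With probability tending to one, the matrices $A^j(w)^{\pm1}$ and $A^j(w')^{\pm1}$ have norm at most $e^{2\tau m}$.

Since $r_w=r_{w'}$, the map $\phi_w\phi_{w'}^{-1}$ is the translation by $b$. Set $B_j=A^j(w)^{-1}A^j(w')$. The spaces $W^j(w)$ and $W^j(w')$ are $e^{-K'm}$-close. Applying $(A^j(w),\phi_w^{-1})^{-1}$, which is $e^{O(m)}$-Lipschitz, gives the claim.
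\end{proof}

\subsection{Arithmetic of the translation parts}

\begin{lemma}\label{null}
Let $W$ be a subspace which is not invariant under all $[\mathrm{Id},b]$. There exist an integer $a\ge1$ and a complex polynomial $P$ on $d\times d$ matrices, with degree and coefficients bounded by $a$, such that for all $B\in\GL_d(\Z)$ and $b\in\R$,
\[
|b-P(B)|\le(2+\|B\|+|b|)^a\,\dist([B,b]W,W)^{1/a}.
\]
\end{lemma}

\begin{proof}
The pairs $[B,b]$ with complex entries and $\det B=\pm1$ which preserve $W\otimes\C$ form an algebraic group. Its intersection with $\{\mathrm{Id}\}\times\C$ is a proper algebraic subgroup of $\C$, hence is trivial. The projection to $B$ is thus injective. In characteristic zero, it is therefore an isomorphism onto a closed subgroup. So $b=P(B)$ on the group, for some polynomial $P$.

The group is defined by $(\det B)^2=1$ and by the vanishing of the entries of $\pi_{W^\perp}[B,b]\pi_W$, where $\pi$ denotes orthogonal projection. By the Nullstellensatz, a power of $b-P(B)$ lies in the ideal generated by these equations. Evaluating this identity gives the inequality.
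\end{proof}

\begin{lemma}\label{Winv}
Almost surely, $W_0$ is invariant under $[\mathrm{Id},b]$ for all $b\in\R$.
\end{lemma}

\begin{proof}
Assume not. For each $a$, the subspaces satisfying the conclusion of Lemma~\ref{null} form a closed set. So there are an integer $a$ and an event $\Omega\in\cF_0$ of positive probability on which $W_0$ satisfies it. Set $\Psi(B)=(1\oplus B)^{\otimes a}$. Its entries include all monomials of degree at most $a$ in those of $B$. We view it as a vector of $\Z^N$, with $N=(d+1)^{2a}$. From now on, constants may depend on $a$.

Fix $J$, and apply Lemma~\ref{loops} at times $n_j\le Jm$, with $K$ large. Put
\[
B'_j=A_{0,n_j}^{-1}B_jA_{0,n_j},\qquad\varrho_j=r_{\omega|n_j}.
\]
With probability tending to one, the matrices $A_{0,n_j}^{\pm1}$ have norm $e^{O_J(m)}$. By \eqref{Wequiv}, the element $[B'_j,\varrho_jb]$ then moves $W_0$ by at most $e^{-Km+O_J(m)}$. On $\Omega$, we deduce
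\[
|\varrho_jb-P(B'_j)|\le e^{-Km/a+O_J(m)}.
\]
Now $P(B)$ is a linear function of $\Psi(B)$, and $|b|\ge e^{-m}$. Hence, for integers $h_j$ of size $e^{O_J(m)}$,
\begin{equation}\label{relation}
\sum\nolimits_jh_j\Psi(B'_j)=0\quad\Longrightarrow\quad\Bigl|\sum\nolimits_jh_j\varrho_j\Bigr|\le e^{-Km/a+O_J(m)}.
\end{equation}
This holds on $\Omega$ outside an event whose probability tends to zero, and the implicit constants do not depend on $K$.

\medskip
\noindent\underline{Case 1: some $r_i$ is transcendental.} Take $J=N$ and $n_j=j$. The event $\omega_0=\dots=\omega_{N-1}=i$ is independent of $\Omega$, so the two events meet in positive probability. On their intersection $\varrho_j=r_i^j$. The $N+1$ vectors $\Psi(B'_j)\in\Z^N$ satisfy a non-trivial integer relation of size at most $e^{Cm}$. By \eqref{relation}, for \emph{every} large $m$ there is a non-zero integer polynomial $Q$, of degree at most $N$ and height at most $e^{Cm}$, with $|Q(r_i)|\le e^{-Km/a+Cm}$.

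The uniform exponent of polynomial approximation in degree $N$ of a transcendental real number is at most $2N-1$, by Davenport--Schmidt \cite[Theorem 2b]{DS}. Taking $K$ large gives a contradiction.

\medskip
\noindent\underline{Case 2: all the $r_i$ are algebraic.} By assumption, $\vartheta:=\sum_ip_i\log|r_i|_v$ is non-zero for some finite place $v$. We normalize $|\cdot|_v$ to extend a $p$-adic absolute value of $\Q$. Let $q$ be a large integer, and take $J=q^N$ and $n_j=jm$.

The number $\sum_jh_j\varrho_j$ lies in a fixed number field and has logarithmic height $O_J(m)$. If $K$ is large in terms of $J$, Liouville's inequality shows that the conclusion of \eqref{relation} forces this number to vanish. We may also assume, at the cost of a probability tending to zero, that
\begin{equation}\label{lln}
\|A_{n_j,n_{j+1}}^{\pm1}\|\le e^{2\tau m}\quad(j<J),\qquad\log|\varrho_j|_v=jm\vartheta+o(m)\quad(j\le J).
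\end{equation}

For an interval of integers $I\subseteq[0,J)$, let $E(I)$ be the span of the vectors $\Psi(B'_j)$, $j\in I$. Let $f(\ell)$ be the least dimension of $E(I)$ over intervals with $\ell$ elements. The function $f$ is non-decreasing with values in $[1,N]$. So $f(\ell)=f(q\ell)$ for some $\ell\in\{1,q,\dots,q^{N-1}\}$. Choose $I$ with $q\ell$ elements achieving the minimum. Then $E(I')=E(I)$ for every subinterval $I'\subset I$ with $\ell$ elements.

Fix such an $I'$, with first element $j_0$, and fix $j\in I$. Conjugation by $\Psi(A_{0,n_{j_0}})$ is an automorphism of $\Z^N$. By \eqref{lln}, it sends the vectors $\Psi(B'_{j'})$, $j'\in I'$, to vectors of size $e^{O(\ell m)}$, with an implicit constant \emph{independent of $q$}. Cramer's rule gives a relation
\[
h\,\Psi(B'_j)=\sum_{j'\in I'}h_{j'}\Psi(B'_{j'}),\qquad1\le h\le e^{C\ell m},
\]
with integer coefficients of size $e^{O_J(m)}$, and $C$ independent of $q$. It follows that $h\varrho_j=\sum_{j'}h_{j'}\varrho_{j'}$. As $|h|_v\ge1/h$, the ultrametric inequality yields
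\[
\log|\varrho_j|_v\le\max_{j'\in I'}\log|\varrho_{j'}|_v+C\ell m.
\]
Place $j$ and $I'$ at opposite ends of $I$, in the order dictated by the sign of $\vartheta$. By \eqref{lln}, we get $(q-1)|\vartheta|\le C+o(1)$. This is absurd for large $q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{saturated}]
Let $f$ be a polynomial of degree at most $D$ vanishing on $Z^k_0$. The function
\[
(\xi,s)\longmapsto\langle\xi,\beta_0\rangle^D\,f\Bigl(\frac{\xi}{\langle\xi,\beta_0\rangle}-s\beta_0\Bigr)
\]
is a linear function of $\mathbf v(\xi,s)$. Its value at $(\xi_0,s_0)$ is $f(\alpha_0)$, which is zero almost surely given $\cF_0$. So the linear function vanishes on $W_0$. By Lemma~\ref{Winv}, it vanishes at $\mathbf v(\xi_0,s_0+b)$ for all $b$, which means that $f(\alpha_0-b\beta_0)=0$.

Since $D$ is arbitrary and $Z^k_0$ is algebraic, we obtain $\alpha_0+\R\beta_0\subseteq Z^k_0$. Finally, $Z^k_0$ is an orbit of a subgroup of $N_0$, and $N_0$ commutes with translations along $\beta_0$.
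\end{proof}

\begin{proof}[Proof of Theorem~\ref{stiff}]
Translations along $\beta_0$ belong to $N_0$. By Propositions~\ref{homog} and \ref{saturated}, they preserve $\rho^k_0$. We first deduce that $\nu$ is invariant under the horocycle flow.

Let $\hat\nu$ be the law of $(\omega_{<0},x_0)$, and let $u(s)$ act on the second coordinate. Let $\Omega_s$ be the set of points for which $X_{<0}$ stays constant along the horocycle segment from $x_0$ to $u(s)x_0$. On $\Omega_s$, the map $u(s)$ is the translation $\alpha_0\mapsto\alpha_0+s\beta_0$ inside $\Pi_0$. Disintegrating over $\cF_0$, we see that it sends $\hat\nu|_{\Omega_s}$ to $\hat\nu|_{\Omega_{-s}}$.

Now $u(s)g_w=g_wu(r_ws)$, and $\omega_{[-n,0)}$ is independent of $\cX_{-n}$. So $u(s)$ also preserves the measure on the larger set where only $X_{<-n}$ is required to stay constant. By Proposition~\ref{leaf} and its proof, these sets increase to a set of full measure. Hence $\nu$ is invariant under all $u(s)$.

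Stationarity now reads $\nu=\sum_ip_i\,a(t_i)_\star\nu$. By the Choquet--Deny theorem, $\nu$ is invariant under each $a(t_i)$. Fix $i$, and set $\nu_\eps=\frac1\eps\int_0^\eps a(t)_\star\nu\dd t$. The measure $\nu_{t_i}$ is invariant under all $a(t)u(s)$, hence under $G$ by Fact~\ref{magic} and ergodic decomposition. For $\eps\le t_i$, the measure $\nu_\eps$ has a bounded density with respect to $\nu_{t_i}$. This density is invariant under the horocycle flow, hence under $G$ by the Mautner phenomenon. Letting $\eps\to0$, we find that $\nu$ is $G$-invariant. It is ergodic, so it is affine.
\end{proof}

\section{From stiffness to equidistribution}\label{sec-equi}

We return to the walk $(y_n)$ of Section~\ref{sec-rec}. To identify its limit, we need to exclude the proper affine submanifolds of $\cM_x$.

\begin{proposition}[Avoidance]\label{avoid}
Let $\cN\subsetneq\cM_x$ be an affine invariant submanifold. Almost surely, every limit point $\nu$ of $\frac1N\sum_{n<N}\delta_{y_n}$ satisfies $\nu(\cN)=0$.
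\end{proposition}

\begin{proof}
Note that $x\notin\cN$. For $y\notin\cN$, let $\Phi(y)=\log^+(1/\delta(y))$, where $\delta(y)$ is the distance from $y$ to the cone over $\cN$. Then $|\Phi(gy)-\Phi(y)|\le2\log\|g\|$. Write $b'_w=\psi'(s_0)b_w$ and $g'_w=a(t_w)u(b'_w)$. For $j\geq1$, set
\[
D_j(y)=\sum_{|w|=j}p_w\bigl(\Phi(g'_wy)-\Phi(y)\bigr).
\]
This function is continuous off $\cN$, and bounded by $O(j)$. We extend it to $\cN$ by taking upper limits, which makes it upper semicontinuous.

By \eqref{walk}, the conditional expectation of $\Phi(y_{n+j})-\Phi(y_n)$ given $\omega|n$ is $D_j(y_n)+o(1)$ almost surely. Since $\Phi\ge0$, the law of large numbers for martingales gives $\liminf_N\frac1N\sum_{n<N}D_j(y_n)\ge0$. Hence $\nu(D_j)\ge0$. The restriction of $\nu$ to the complement of $\cN$ is stationary. Truncating $\Phi$ and using dominated convergence, we see that $D_j$ has integral zero there. Therefore
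\begin{equation}\label{drift}
\int_{\cN}D_j\dd\nu\ge0\qquad\text{for all }j.
\end{equation}

We now bound $D_j(y)$ for $y\in\cN$. Let $\R^2\otimes V'$ run over the finitely many sheets through $y$, and consider a nearby point $y+(v_1,v_2)$. As $(v_1,v_2)\to0$, its distance to a sheet is comparable, with absolute constants, to the larger of the quotient norms of $v_1$ and $v_2$ modulo $V'$. The element $g'_w$ maps the sheets through $y$ onto those through $g'_wy$, and the first coordinate of the new displacement is $e^{t_w}(v_1+b'_wv_2)$.

Let $\mathfrak m_w(y)$ be the least expansion factor of the transport along $g'_w$, acting on relative cohomology modulo the tautological plane. The least expansion factor modulo $V'$ is at least $\mathfrak m_w(y)$. For each sheet, the bounded set of values $b'_w$ for which
\[
\|v_1+b'_wv_2\|<j^{-1}\max(\|v_1\|,\|v_2\|)\quad\text{modulo }V'
\]
has diameter $O(1/j)$. By \eqref{holder}, the corresponding words have total weight tending to zero as $j\to+\infty$, uniformly in $(v_1,v_2)$. We obtain
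\[
\frac1jD_j(y)\le-\frac1j\sum_{|w|=j}p_w\log\bigl(e^{t_w}\mathfrak m_w(y)\bigr)+o_y(1).
\]

Apply Lemma~\ref{exponents} to the ergodic components of $\nu$. All exponents modulo the tautological plane exceed $-\tau$. So for $\nu$-almost every $y\in\cN$, the right-hand side converges to a negative number. By Fatou's lemma, \eqref{drift} forces $\nu(\cN)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{horo}]
The system defining $\mu^\omega$ is not of unit type. By Proposition~\ref{rec} and Theorem~\ref{stiff}, almost surely, every limit point of $\frac1N\sum_{n<N}\delta_{y_n}$ is a convex combination of affine measures supported in $\cM_x$. There are countably many of these. Proposition~\ref{avoid} shows that the only limit point is $m_x$.

Let $f\in C_c(\cH)$. By \eqref{walk},
\[
\int_0^{t_{\omega|N}}f\bigl(a(t)u(\psi(s_0))x\bigr)\dd t=\sum_{n<N}\int_0^{t_{\omega_n}}f\bigl(a(t)u(\psi_n(s_n))y_n\bigr)\dd t.
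\]
Up to a uniformly small error, the $n$-th term depends only on $\omega|(n+j)$, for a large fixed $j$. By the law of large numbers for martingales, we may replace it by its conditional expectation given $\omega|n$, at a total cost $o(N)$. This expectation is $f^\omega(y_n)+o(1)$, where
\[
f^\omega(y)=\sum_ip_i\int_\R\int_0^{t_i}f\bigl(a(t)u(\psi'(s_0)\phi_i(s))y\bigr)\dd t\dd\sigma(s).
\]
The function $f^\omega$ belongs to $C_c(\cH)$, and $m_x(f^\omega)=\tau\,m_x(f)$. As $t_{\omega|N}/N\to\tau$, and $s_0$ has law $\sigma$, the theorem follows by taking $f$ in a countable dense family.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The measure $\sigma$ has no atoms, so $\cos\theta\ne0$ almost surely. We then have
\[
R_\theta=\begin{pmatrix}\cos\theta&0\\ \sin\theta&1/\cos\theta\end{pmatrix}u(-\tan\theta).
\]
The conjugate of the lower triangular factor by $a(t)$ converges to a diagonal element as $t\to+\infty$. Since $m_x$ is $G$-invariant, $R_\theta x$ is generic for $m_x$ as soon as $u(-\tan\theta)x$ is. We conclude by applying Theorem~\ref{horo} with $\psi=-\tan$.
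\end{proof}

\end{document}
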